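# The tetrahedral partition is the spectral minimal 4-partition of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among four disjoint open subsets of the round 2-sphere, the largest of the first Dirichlet eigenvalues is smallest exactly for the faces of a regular spherical tetrahedron. We prove this conjecture, together with its analogue for spheres, balls and Gaussian space in every ambient dimension $n\ge3$. As a consequence, the three lowest frequencies of free boundary points of optimal partitions in $\mathbb R^3$ are $1$, $3/2$ and $1.8257\ldots$, attained only by the plane, the triple junction and the tetrahedral junction. The proof combines Neumann bracketing on a rotating cube with an equivariant obstruction, and uses no numerical computation.

## 1. Introduction

For an open subset $D$ of a manifold $X$ with a smooth measure $\mu$, put

$$
\lambda(D)=\inf_{0\ne u\in C_c^\infty(D)}\frac{\int|\nabla u|^2\,d\mu}{\int u^2\,d\mu},
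\qquad
\mathfrak L_k(X)=\inf\ \max_{1\le i\le k}\lambda(D_i).
$$

The second infimum is over pairwise disjoint nonempty open sets $D_1,\dots,D_k\subset X$. Its minimizers are the *spectral minimal $k$-partitions*.

In the plane, minimal partitions are nodal partitions of Aharonov–Bohm operators with half-integer poles at the odd junctions [HH1]. This is a main motivation for studying moving and colliding poles, as in [AFL]. The number and positions of the poles are not known in advance, however, and few minimal partitions with junctions of odd order have been determined.

### Previous results

- Helffer, Hoffmann-Ostenhof and Terracini [HHT2] proved that three equal lunes form the minimal 3-partition of $\mathbb S^2$.
- Ognibene and Velichkov [OV1] extended this to all spheres; see also Soave and Terracini [ST].
- Sundqvist [Su] recently deduced from [HHT2] the corresponding result for the disk and the Gaussian plane.

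For $k=4$ on $\mathbb S^2$, the regular tetrahedron has been the expected answer since [HHT2]; see [Bo] for related computations on the sphere and the ball. To my knowledge, the best bounds were

$$4.93\ldots\le\mathfrak L_4(\mathbb S^2)\le5.159\ldots,$$

given by the Faber–Krahn inequality and by the tetrahedron itself.

### Results

Let

$$a_1=(1,1,1),\quad a_2=(-1,-1,1),\quad a_3=(1,-1,-1),\quad a_4=(-1,1,-1),$$

and define the tetrahedral cones

$$T_i=\{x\in\mathbb R^3:\ a_i\cdot x>a_j\cdot x\text{ for all }j\ne i\}.$$

Define $\tau$ and $\alpha>0$ by

$$\tau=\lambda(T_1\cap\mathbb S^2)=\alpha(\alpha+1).$$

Numerically, $\tau=5.159145\ldots$ [DS] and $\alpha=1.8257\ldots$. We will not use these values.

Let $n\ge3$, and write points of $\mathbb R^n$ as $z=(x,y)\in\mathbb R^3\times\mathbb R^{n-3}$. We treat three spaces simultaneously. Here $j_{\nu,m}$ is the $m$-th positive zero of the Bessel function $J_\nu$.

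| $X$ | $\mu$ | $\Lambda$ |
|---|---|---|
| sphere $\mathbb S^{n-1}$ | surface measure | $\alpha(\alpha+n-2)$ |
| open unit ball $B^n$ | Lebesgue measure | $j_{\alpha+n/2-1,\,1}^2$ |
| $\mathbb R^n$ | standard Gaussian measure | $\alpha$ |

Put $\Omega_i=X\cap(T_i\times\mathbb R^{n-3})$.

**Theorem 1.** *In each of these cases, $\mathfrak L_4(X)=\Lambda$. A 4-partition $(D_i)$ is minimal if and only if, after an orthogonal transformation, $D_i\subset\Omega_i$ and $\Omega_i\setminus D_i$ has zero capacity for each $i$. In particular, $\mathfrak L_4(\mathbb S^2)=\tau$.*

Thus the Aharonov–Bohm operator associated with the minimal 4-partition of $\mathbb S^2$ has four poles, at the vertices of a regular tetrahedron.

Partitions of spheres govern the singularities of optimal partitions in general domains. Let $\mathcal S$ be the class of tuples $u=(u_1,\dots,u_N)$ of nonnegative functions in $H^1_{\rm loc}(\mathbb R^n)$ such that

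$$u_iu_j=0\ \ (i\ne j),\qquad \Delta u_i\ge0,\qquad \Delta\Big(u_i-\sum_{j\ne i}u_j\Big)\le0 .$$

Blow-ups at interior free boundary points of spectral optimal partitions, and of harmonic maps into locally finite trees, are homogeneous elements of $\mathcal S$. Their degree is the Almgren frequency of the point; see [OV2]. We write $|u|=\sum u_i$ and call the connected components of $\{|u|>0\}$ the *phases* of $u$.

The two lowest frequencies are known to be $1$ and $3/2$, followed by a gap $(3/2,3/2+\delta)$ with a non-explicit $\delta$ [SW, OV1]. We find the exact gap in dimension three.

**Theorem 2.** *Let $0\ne u\in\mathcal S$ be homogeneous of degree $\gamma>0$.*

*(a) If $n\ge3$ and $u$ has at least four phases, then $\gamma\ge\alpha$. Equality holds exactly when the phases are the cones $T_i\times\mathbb R^{n-3}$, up to an orthogonal transformation. They then determine $|u|$ up to a constant factor.*

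*(b) If $n=3$, then $\gamma\in\{1,3/2\}\cup[\alpha,\infty)$. For $\gamma=1$, $3/2$ and $\alpha$, the phases are respectively two half-spaces, three wedges of angle $2\pi/3$, and four tetrahedral cones.*

A simpler version of the method gives the following.

**Theorem 3.** *Let $k\ge2$.*

*(a) Equal sectors form a minimal $k$-partition of the planar annulus $\{1<|x|<1+\ell\}$ whenever $\ell\le2\sqrt3\,\pi/k$.*

*(b) Equal strips of width $1/k$ form a minimal $k$-partition of the torus $(\mathbb R/\mathbb Z)\times(\mathbb R/b\mathbb Z)$ whenever $b\le2/k$.*

Theorem 3 is new for odd $k$. Thin Dirichlet annuli are listed as an open case in [HH2] and [BH, §7.5]. For tori, the known range was $b<1/k$ [HH2], slightly enlarged in [BL].

All our minimality statements concern the maximum of the eigenvalues. We make no claim about minimizers of their sum.

### Idea of the proof

The six edges of a tetrahedron are diagonals of the six faces of a cube. We show that the second Neumann eigenvalue of a spherical cube face is exactly $\tau$. Hence two functions with disjoint supports cannot both have Rayleigh quotient below $\tau$ on the same face.

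Suppose that four such functions have quotient below $\tau$ on the sphere. For every position of the cube, each function then has quotient below $\tau$ on at least one face, and no two share a face. The ways of distributing six faces among four functions form a two-dimensional complex. The threefold symmetry of the cube forbids an equivariant map from $SO(3)$ to this complex.

The complex is a deleted product, as in the topological Tverberg theorem [BSS, Ma]. A Borsuk–Ulam argument of a different kind appears in [HHT2]. Our treatment of the extra dimensions adapts the bisection argument for bubble clusters [Hu].

## 2. The spectrum of a cube face

Let $h_i$ be the positive harmonic function on $T_i$ that is homogeneous of degree $\alpha$ and vanishes on $\partial T_i$. Extend it by zero, and normalize the four functions to be congruent.

Put $\rho=1$ for the sphere and Gaussian space. For the ball, put $\rho(z)=|z|^{-\nu}J_\nu(j_{\nu,1}|z|)$ with $\nu=\alpha+n/2-1$. Then

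$$\psi_i(z)=\rho(z)h_i(x)$$

is a positive Dirichlet eigenfunction of $\Omega_i$ with eigenvalue $\Lambda$. In the Gaussian case the operator is $-\Delta+z\cdot\nabla$. Consequently

$$\lambda(\Omega_i)=\Lambda,\qquad \mathfrak L_4(X)\le\Lambda. \tag{1}$$

**Lemma 4.** *We have $\tau<6$, that is, $\alpha<2$.*

*Proof.* Explicitly,

$$T_1=\{x_1+x_2>0,\ x_2+x_3>0,\ x_1+x_3>0\}.$$

So $T_1\cap\mathbb S^2$ contains the cap $\{x\in\mathbb S^2:x_1+x_2+x_3>1\}$, and has larger area. The harmonic quadratic $(x_1+x_2+x_3)^2-|x|^2$ is positive on this cap and vanishes on its boundary. The cap therefore has first eigenvalue $6$, and strict domain monotonicity gives the claim. ∎

Let

$$K=\{x\in\mathbb R^3:\ x_3>\max(|x_1|,|x_2|)\}$$

be the cone over the top face of the cube $[-1,1]^3$. The plane $x_1+x_2=0$ divides it into $K\cap T_1$ and $K\cap T_2$. Its two diagonal reflections are

$$\sigma x=(x_2,x_1,x_3),\qquad \sigma'x=(-x_2,-x_1,x_3).$$

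On $\overline K$ define

$$f=h_1-h_2,\qquad g(x)=f(-x_1,x_2,x_3).$$

The function $f$ is $\sigma$-even and $\sigma'$-odd, and has the sign of $x_1+x_2$ throughout $\overline K$. The function $g$ is $\sigma$-odd and $\sigma'$-even, and has the sign of $x_2-x_1$.

**Lemma 5.** *The first three Neumann eigenvalues of $K\cap\mathbb S^2$ are $0,\tau,\tau$, and the fourth is larger. The eigenspace of $\tau$ is spanned by $f$ and $g$.*

*Proof.* The reflections $\sigma$ and $\sigma'$ commute, so it suffices to consider eigenfunctions that are even or odd under each.

The $\sigma'$-odd eigenfunctions correspond to the mixed problem on the triangle $K\cap T_1\cap\mathbb S^2$. This problem has a Dirichlet condition on $x_1+x_2=0$, and Neumann conditions on $x_3=x_1$ and $x_3=x_2$. Since $h_1$ is invariant under permutations of the coordinates, it satisfies these conditions. It is positive, so it is the ground state of the mixed problem, which is simple. Thus a $\sigma'$-odd eigenfunction has eigenvalue at least $\tau$, with equality only for multiples of $f$. The same holds for $\sigma$ and $g$.

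An eigenfunction that is even under both reflections restricts to a Neumann eigenfunction on

$$\{x_3>x_1>|x_2|\}\cap\mathbb S^2.$$

This triangle is a fundamental chamber of the tetrahedral reflection group, whose mirrors are the planes $x_i=\pm x_j$. By even reflection, the restriction extends to a spherical harmonic invariant under that group. The group contains all coordinate permutations and all simultaneous sign changes of two coordinates. Its invariant polynomials of degree at most two are therefore spanned by $1$ and $|x|^2$. So the eigenvalue is either $0$, with constant eigenfunction, or at least $12>\tau$. ∎

Now put

$$C=X\cap\big(\mathbb R^3\times(0,\infty)^{n-3}\big),\qquad W=X\cap\big(K\times(0,\infty)^{n-3}\big).$$

For $n=3$ the last factor is absent. A *window* is a set $RW$ with $R\in O(n)$.

The six faces of the cube divide $C$, up to a null set, into six windows. By tetrahedral symmetry we may label them $W_{ab}$, for the pairs $\{a,b\}\subset\{1,2,3,4\}$, so that $W_{ab}\subset\overline{\Omega_a\cup\Omega_b}$. Thus $W=W_{12}$.

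Let $V=H^1(W,\mu)$; in the case of the ball, require also zero trace on $\partial B^n\cap\partial W$. The eigenvalues of $W$ will be those of the form $\int_W|\nabla u|^2d\mu$ on $V$.

**Lemma 6.** *The embedding $V\subset L^2(W,\mu)$ is compact. The eigenvalues of $W$ satisfy*

$$\kappa_1<\kappa_2=\kappa_3=\Lambda<\kappa_4,$$

*and the eigenspace of $\Lambda$ is spanned by $\rho f$ and $\rho g$.*

*Proof.* For a convex polyhedral cone in $\mathbb R^d$, write the Neumann eigenvalues of its spherical section as $\beta_l(\beta_l+d-2)$, with exponents $0=\beta_1<\beta_2\le\cdots$. Separation of variables gives complete systems of eigenfunctions, with eigenvalues

$$\beta_l+2m\quad(m\ge0) \tag{2}$$

on the Gaussian cone, and

$$j_{\beta_l+d/2-1,\,m}^2\quad(m\ge1) \tag{3}$$

on the intersection of the cone with the unit ball. The radial factors are $r^{\beta_l}$ times Laguerre polynomials in $r^2/2$ in the first case, and $r^{1-d/2}$ times Bessel functions in the second. All these spectra are discrete, which gives compactness.

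*Gaussian space.* By (2) and Lemmas 4 and 5, the Gaussian spectrum of $K$ consists of $0,\alpha,\alpha$ and larger numbers. The Gaussian Neumann spectrum of a half-line is $0,2,4,\dots$. Since $\alpha<2$, the spectrum of the product $K\times(0,\infty)^{n-3}$ also consists of $0,\alpha,\alpha$ and larger numbers.

*The sphere.* Apply (2) to this product cone. Its exponents occur in its Gaussian spectrum, counting multiplicity. The functions $1,f,g$ show that $0,\alpha,\alpha$ are exponents. Hence $\beta_2=\beta_3=\alpha<\beta_4$.

*The ball.* Put $s=n/2-1$. Bessel zeros increase with the order, so by (3) it remains to check that $j_{s,2}>j_{s+\alpha,1}$. At $t=j_{s,2}$ we have $J_s(t)=0$ and $J_s'(t)>0$. The Bessel recurrences give

$$J_{s+2}(t)=-\frac{2(s+1)}{t}J_s'(t)<0.$$

Hence $j_{s,2}>j_{s+2,1}>j_{s+\alpha,1}$. ∎

For $G\subset X$, write

$$Q_G(u)=\int_G\big(|\nabla u|^2-\Lambda u^2\big)\,d\mu .$$

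**Lemma 7.** *Let $u,v\in V$ be nonnegative and nonzero, with $uv=0$, $Q_W(u)\le0$ and $Q_W(v)\le0$. Then $Q_W(u)=Q_W(v)=0$, and $u-cv\in\operatorname{span}(\rho f,\rho g)$ for some $c>0$.*

*Proof.* The first eigenfunction of $W$ is positive, so it is orthogonal to $u-cv$ for some $c>0$. Since $uv=0$, we have $\nabla u\cdot\nabla v=0$ almost everywhere. Lemma 6 gives

$$0\le Q_W(u-cv)=Q_W(u)+c^2Q_W(v)\le0 .$$

Equality holds throughout, so $u-cv$ is an eigenfunction for $\Lambda$. ∎

## 3. A topological proposition

We use the Borsuk–Ulam theorem and the following case of Dold's theorem [Do], [Ma, §6.2].

> If $\mathbb Z_3$ acts freely on $\mathbb S^3$, and freely and simplicially on a finite simplicial complex $Y$ of dimension at most $2$, then there is no continuous equivariant map $\mathbb S^3\to Y$.

**Proposition 8.** *Let $q_1,\dots,q_4\in L^1(X,\mu)$ have negative integrals. Then there is $R\in O(n)$ such that*

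*(i) $\int_{RC}q_i\,d\mu<0$ for all four indices $i$;*

*(ii) $\int_{RW}q_i\,d\mu<0$ for at least two indices $i$.*

*Proof.* **Step 1: the extra dimensions.** This step is empty when $n=3$. Suppose that $0\le j\le n-4$, and that we have orthonormal vectors $e_1,\dots,e_j$ such that every $q_i$ has negative integral over

$$C_j=\{z\in X:\ z\cdot e_1>0,\dots,z\cdot e_j>0\}.$$

This holds for $C_0=X$.

The unit sphere of $\{e_1,\dots,e_j\}^\perp$ has dimension at least $3$. On this sphere the map

$$e\longmapsto\Big(\int_{C_j}\operatorname{sgn}(z\cdot e)\,q_i\,d\mu\Big)_{i=1,2,3}$$

is continuous and odd. By the Borsuk–Ulam theorem it vanishes at some $e$. Each of $q_1,q_2,q_3$ then has negative integral over both sets $C_j\cap\{\pm z\cdot e>0\}$. The function $q_4$ has negative integral over at least one of them. Choose $e_{j+1}=\pm e$ accordingly.

After $n-3$ steps and an orthogonal change of coordinates, we have $\int_Cq_i\,d\mu<0$ for all $i$.

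**Step 2: rotating the cube.** Let $SO(3)$ act on the variable $x$. This action preserves $C$. Let $\mathcal W$ be the set of the six windows $W_{ab}$. For $A\in SO(3)$ and $w\in\mathcal W$, put

$$m_{i,w}(A)=\max\Big(0,-\int_{Aw}q_i\,d\mu\Big),\qquad t_{i,w}(A)=\frac{m_{i,w}(A)}{\sum_{w'\in\mathcal W}m_{i,w'}(A)} .$$

The denominator is positive, because the windows $Aw$ tile $C$. So $t(A)$ is a $4\times6$ matrix depending continuously on $A$.

Suppose that no window $Aw$ gives a negative integral for two indices. Then $t$ takes values in the set $Y$ of nonnegative $4\times6$ matrices whose rows sum to $1$ and whose columns each contain at most one nonzero entry.

The set $Y$ is a finite polyhedral complex. Its cells are indexed by four disjoint nonempty sets $S_1,\dots,S_4\subset\mathcal W$, the supports of the rows. Such a cell is a product of four simplices and has dimension

$$\sum_{i=1}^4(|S_i|-1)\le6-4=2 .$$

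Let $P\in SO(3)$ permute the three coordinates cyclically. It permutes $\mathcal W$ in two cycles of length three. It therefore defines an action of $\mathbb Z_3$ on $Y$ by permuting columns, which is simplicial after barycentric subdivision. A fixed matrix would have at least three nonzero entries in each row, hence at least twelve in all. A matrix in $Y$ has at most six. So the action is free.

By construction,

$$t_{i,w}(AP)=t_{i,Pw}(A).$$

Let $\pi:\mathbb S^3\to SO(3)$ be the covering by unit quaternions, and let $\omega$ be the lift of $P$ that has order three. Right multiplication by $\omega$ defines a free action of $\mathbb Z_3$ on $\mathbb S^3$. The map $t\circ\pi:\mathbb S^3\to Y$ is equivariant, contradicting Dold's theorem.

Thus some $Aw$ gives negative integrals for two indices. It has the form $RW$ with $R\in SO(3)$, and $RC=C$. ∎

## 4. The lower bound in Theorem 1

Suppose that $D_1,\dots,D_4$ are disjoint open sets with $\lambda(D_i)<\Lambda$ for all $i$. Choose nonnegative $u_i\in H^1_0(D_i)$ with $Q_X(u_i)<0$, and extend them by zero.

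Apply Proposition 8 to $q_i=|\nabla u_i|^2-\Lambda u_i^2$. It gives $R\in O(n)$ and $i\ne j$ such that

$$Q_W(u_i\circ R)<0,\qquad Q_W(u_j\circ R)<0 .$$

This contradicts Lemma 7. Together with (1), it proves that $\mathfrak L_4(X)=\Lambda$. ∎

## 5. Uniqueness in Theorem 1

Removing a set of zero capacity does not change a Dirichlet eigenvalue, so the partitions described in Theorem 1 are minimal. For the converse we need a continuation lemma that assumes no boundary regularity.

**Lemma 9.** *Let $D,O\subset X$ be open, with $O$ connected. Let $u\in H^1_0(D)$ be real analytic in $D$ and extended by zero. Let $\psi$ be positive and real analytic in $O$. If $u=\psi$ on a subset of $O$ of positive measure, then $u=\psi$ almost everywhere in $O$.*

*Proof.* Since $\psi>0$, the coincidence set meets some component $G$ of $D\cap O$ in positive measure. By analyticity, $u=\psi$ on $G$.

For $\zeta\in C_c^\infty(D)$, the function $\zeta\mathbf 1_G$ is smooth in $O$, with gradient $\mathbf 1_G\nabla\zeta$. Approximating $u$ by such functions shows that $\psi\mathbf 1_G=u\mathbf 1_G$ belongs to $H^1_{\rm loc}(O)$. Hence $\mathbf 1_G\in H^1_{\rm loc}(O)$. A Sobolev characteristic function on a connected open set is constant, so $G$ has full measure in $O$. ∎

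Let $(D_i)$ be a minimal partition. The embedding $H^1_0(X,\mu)\subset L^2(X,\mu)$ is compact. We can therefore choose a first eigenfunction $u_i$ of $D_i$ that is positive and analytic on one component $D_i'$ and zero elsewhere. Then $Q_X(u_i)\le0$.

Call a set $G$ *good for $i$* if $u_i$ does not vanish almost everywhere on $G$ and $Q_G(u_i)\le0$.

### Step 1: a window that is good for two indices

For $\varepsilon>0$, apply Proposition 8 to

$$q_i^\varepsilon=|\nabla u_i|^2-(\Lambda+\varepsilon)u_i^2,$$

and let $R_\varepsilon$ be the resulting transformation. Along a sequence $\varepsilon\to0$, the two indices in (ii) are fixed and $R_\varepsilon$ converges. After relabelling and transforming the partition, we may assume that the indices are $1,2$ and that the limit is the identity.

We claim that $C$ is good for all four indices, and that $W$ is good for $1$ and $2$. Let $(G,i)$ be one of these pairs. Passing to the limit in $\int_{R_\varepsilon G}q_i^\varepsilon\,d\mu<0$ gives $Q_G(u_i)\le0$.

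Suppose that $u_i=0$ almost everywhere on $G$. The functions

$$v_\varepsilon=\frac{(u_i\circ R_\varepsilon)|_G}{\|u_i\circ R_\varepsilon\|_{L^2(G,\mu)}}$$

have norm one and energy below $\Lambda+\varepsilon$. They vanish outside $G\setminus R_\varepsilon^{-1}G$, whose measure tends to zero. So they have no subsequence converging in $L^2(G,\mu)$. This contradicts the compactness in Lemma 6, since $G$ consists of one or six windows. The claim follows.

### Step 2: a shared window determines both functions

**Lemma 10.** *Suppose that $W$ is good for two indices $i\ne j$. After a symmetry of the square acting on $(x_1,x_2)$, the functions $u_i$ and $u_j$ are positive multiples of $\psi_1$ and $\psi_2$ on all of $X$.*

*Proof.* By Lemma 7, on $W$ we have

$$\varphi:=u_i-cu_j=\rho\,(af+bg),\qquad c>0,\quad(a,b)\ne(0,0).$$

The symmetries of the square act on $(a,b)$ by all signed permutations, so we may assume $a>0$. We show that $b=0$.

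Choose $z_0\in X$ with $x_1=x_2=x_3>0$ and with all $y$-coordinates positive. At this point $f>0$ and $g=0$. Let $N\subset X$ be a small ball about $z_0$, so that $\varphi>0$ on $N\cap\overline W$. Within $N$, the window $W$ is the region where $x_3$ is the largest of $x_1,x_2,x_3$.

Extend $\varphi$ by even reflection across the two walls of this region:

$$
\tilde\varphi(x,y)=
\begin{cases}
\varphi(x_1,x_2,x_3,y)&\text{if $x_3$ is largest},\\
\varphi(x_3,x_2,x_1,y)&\text{if $x_1$ is largest},\\
\varphi(x_1,x_3,x_2,y)&\text{if $x_2$ is largest}.
\end{cases}
$$

By the Neumann conditions, $\tilde\varphi$ solves the eigenvalue equation in the connected open set

$$O=N\setminus\{x_1=x_2\ge x_3\}.$$

It is positive and analytic there, and equals $u_i$ almost everywhere on $N\cap W$. Lemma 9 gives $u_i=\tilde\varphi$ almost everywhere in $N$.

Since $u_i\in H^1(N)$, the two one-sided limits of $\tilde\varphi$ on the slit must agree. At a point $(s,s,t,y)\in N$ with $s>t$, this says

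$$\varphi(t,s,s,y)=\varphi(s,t,s,y).$$

These two points are exchanged by $\sigma$. As $f$ is $\sigma$-even and $g$ is $\sigma$-odd, we get $b\,g(t,s,s)=0$. But $g(t,s,s)>0$, so $b=0$.

Thus $u_i=a\psi_1$ on $W\cap\Omega_1$. Lemma 9 with $O=\Omega_1$ extends this identity to $\Omega_1$. Applying the lemma again, with $D=\Omega_1$, $O=D_i'$ and the roles of the two functions exchanged, extends it to $D_i'$. Both functions vanish elsewhere. The same argument gives $cu_j=a\psi_2$. ∎

### Step 3: the remaining two functions

Symmetries of the square preserve $C$. By Steps 1 and 2, we may therefore assume that $u_1,u_2$ are multiples of $\psi_1,\psi_2$, and that $C$ is good for every index. The latter property implies that each index has a good window among the six $W_{ab}$.

Call $i$ *identified* if $u_i$ is a multiple of some $\psi_a$. In that case all three windows $W_{ab}$, $b\ne a$, are good for $i$. Indeed, $\psi_a|_{W_{ab}}$ is the positive part of an eigenfunction with eigenvalue $\Lambda$, so $Q_{W_{ab}}(\psi_a)=0$.

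Suppose that $i\in\{3,4\}$ shares a good window $W_{ab}$ with another index. A symmetry of the cube maps the partition $(T_d)$ either to itself or to $(-T_d)$. By Lemma 10, $u_i$ is then a multiple of $\psi_d(x,y)$ or of $\psi_d(-x,y)$ for some $d$. The second alternative is impossible. For $e\ne d$, the open set $(-T_d)\cap T_e$ contains $a_e-a_d$, so $\psi_d(-x,y)$ overlaps $u_1$ or $u_2$. Hence $i$ is identified.

If $3$ or $4$ has a good window other than $W_{34}$, it shares that window with $1$ or $2$. Otherwise $3$ and $4$ share $W_{34}$. In either case, at least three indices are identified. Each of the six windows is good for one of these three, so the last index is identified too.

After relabelling, $u_i=c_i\psi_i$ with $c_i>0$ for every $i$. Thus $D_j'$ and $\Omega_j$ agree up to a null set. For $j\ne i$, the open set $D_i\cap\Omega_j$ is therefore null, hence empty. It follows that $D_i$ lies in the interior of $\overline{\Omega_i}$, which is $\Omega_i$.

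Finally, the continuous function $\psi_i$ belongs to $H^1_0(D_i)$, so it vanishes quasi-everywhere outside $D_i$. It is positive on $\Omega_i$, so $\Omega_i\setminus D_i$ has zero capacity. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We use the following known facts about a nonzero $u\in\mathcal S$.

**(R1)** The function $u$ is locally Lipschitz. Its zero set is a smooth hypersurface outside a closed singular set of Hausdorff dimension at most $n-2$. Near a regular zero, changing the sign of $|u|$ on one side of the hypersurface gives a harmonic function. At a singular point $z_0$, one has $|u(z)|=O(|z-z_0|^{3/2})$. See [CL, TT, ST] and [OV2, §2.4].

**(R2)** If $n=3$ and $u$ is homogeneous, its zero set on $\mathbb S^2$ is a finite graph, possibly including closed curves without vertices. The vertices are the singular points, and each has degree at least three. This is the two-dimensional regularity theory; see [HHT1, HHT2, TT].

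**Part (a).** On the spherical section of a phase, $|u|$ is a positive Dirichlet eigenfunction with eigenvalue $\gamma(\gamma+n-2)$. Theorem 1, applied to four of these sections, gives $\gamma\ge\alpha$.

If $\gamma=\alpha$, the uniqueness statement gives $|u|=\sum c_ih_i$ after an orthogonal transformation. By (R1), the normal derivatives agree across each interface, so all $c_i$ are equal. Conversely, tetrahedral phases force $\gamma=\alpha$.

This case does occur. The tuple $(h_1,\dots,h_4)$ satisfies the inequalities defining $\mathcal S$ away from the edges of the cones, by odd reflection, and the edges have zero capacity.

**Part (b).** Since $\alpha<2$, it suffices to combine (a) with the next lemma. The lemma concerns two-valued harmonic functions with at most two branch rays. These have been studied in [TW, CH], and we give a direct proof of what we need.

**Lemma 11.** *Let $n=3$ and $0<\gamma<2$, and suppose that $u$ has at most three phases. Then, up to a rotation and a constant factor, $|u|$ is $|x_1|$ or $|\operatorname{Re}(x_1+ix_2)^{3/2}|$.*

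*Proof.* By (R1), away from the singular set we can write $|u|=|U|$, where $U$ is locally a harmonic function, defined up to sign. The graph in (R2) is nonempty, because a positive eigenfunction on $\mathbb S^2$ has eigenvalue zero. If the graph has $c\ge1$ components and $F\le3$ faces, Euler's formula gives

$$\sum_v(\deg v-2)=2(F-1-c)\le2 .$$

The number of odd vertices is even. So either no vertex is odd, or there are exactly two vertices $p,q$, both of degree three.

In the first case $U$ is single-valued. It extends harmonically across the singular set, which lies in finitely many closed rays. So it is a homogeneous polynomial, and $\gamma=1$.

In the second case the origin is singular, so $\gamma\ge3/2$. Near $p$, let $d$ be the distance to the ray through $p$. By (R1), homogeneity and interior estimates for harmonic functions,

$$U=O(d^{3/2}),\qquad \nabla U=O(d^{1/2}).$$

Write $\partial_p=p\cdot\nabla$. Since $p=x/|x|+O(d)$, Euler's identity $x\cdot\nabla U=\gamma U$ gives $\partial_pU=O(d^{3/2})$. Another interior estimate yields

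$$\nabla\partial_pU=O(d^{1/2})\quad\text{near }p. \tag{4}$$

The same estimate holds for $\partial_qU$ near $q$.

Put $G=\partial_p\partial_qU$. By these estimates, $|G|$ extends continuously to $\mathbb S^2$ and vanishes at $p$ and $q$. Elsewhere, each branch of $G$ is harmonic and homogeneous of degree $\gamma-2$, so

$$\Delta_{\mathbb S^2}G=(2-\gamma)(\gamma-1)\,G .$$

The coefficient is positive. Thus $|G|$ cannot have a positive maximum, and $G\equiv0$.

Choose a plane through $0$, $p$ and $q$, and let $H$ be either open half-space that it bounds. On $H$, the function $U$ has a single-valued branch. Its derivative $\partial_pU$ is harmonic, homogeneous of degree $\gamma-1$, and constant in the direction $q$. In a complex coordinate $w$ on $q^\perp$, it therefore equals $\operatorname{Re}(Aw^{\gamma-1})$ for some $A\in\mathbb C$. On $H\cap\mathbb S^2$ we have $|w|\le1$, so

$$|\nabla\partial_pU|=(\gamma-1)|A|\,|w|^{\gamma-2}\ge(\gamma-1)|A| .$$

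Letting $x\to p$ and using (4), we obtain $A=0$.

Hence $|u|$ is constant in the direction $p$. Its phases are then wedges of angle $\pi/\gamma$, whose angles add up to $2\pi$. So $2\gamma$ is an integer, and $\gamma=3/2$. The three amplitudes agree by (R1). ∎

Theorem 2 identifies the blow-ups at frequency $\alpha$, but says nothing about the regularity of the free boundary near such points. Regularity near $T$-junctions is the subject of the recent preprint [TJ]. Its full text was not available to me, and it is not used here.

## 7. Proof of Theorem 3

Let $M$ be a disk, a round annulus or a rectangular flat torus, with angular coordinate $\theta\in\mathbb R/2\pi\mathbb Z$. On the torus, $\theta$ is $2\pi$ times the first coordinate. Let $E_1(m)<E_2(m)\le\cdots$ be the eigenvalues in the other variable at angular frequency $m\ge0$, with Dirichlet conditions on $\partial M$.

**Proposition 12.** *If $k\ge2$ and $E_1(k/2)\le E_2(0)$, then $\mathfrak L_k(M)=E_1(k/2)$, and equal sectors form a minimal partition.*

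*Proof.* Put $E=E_1(k/2)$. A sector of opening $2\pi/k$ has first Dirichlet eigenvalue $E$. With Neumann conditions on its two sides, its eigenvalues are $E_j(lk/2)$, for $j\ge1$ and $l\ge0$. By hypothesis, the second of these is $E$.

Suppose that $k$ disjointly supported nonnegative functions $u_i\in H^1_0(M)$ have Rayleigh quotients below $E$. Let $S_\theta$ be the sector between $\theta$ and $\theta+2\pi/k$, and put

$$G_i=\Big\{\theta:\ \int_{S_\theta}\big(|\nabla u_i|^2-Eu_i^2\big)<0\Big\}.$$

These sets are open. They are pairwise disjoint, by the argument of Lemma 7.

The sectors indexed by an orbit $\theta+(2\pi/k)\mathbb Z$ tile $M$, so each $G_i$ meets every orbit. An orbit has exactly $k$ points, so each of its points lies in some $G_i$. The circle is therefore a disjoint union of $k\ge2$ nonempty open sets, which is impossible. ∎

For the torus, $E_1(k/2)=k^2\pi^2$ and $E_2(0)=4\pi^2/b^2$. This proves Theorem 3(b).

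For the annulus, the radial operator is unitarily equivalent to $-\partial_r^2+(m^2-\frac14)r^{-2}$ on $(1,1+\ell)$. Therefore

$$E_1(k/2)\le\frac{\pi^2}{\ell^2}+\frac{k^2-1}4,\qquad E_2(0)\ge\frac{4\pi^2}{\ell^2}-\frac14 .$$

The hypothesis of Proposition 12 holds when $k^2\ell^2\le12\pi^2$. This proves Theorem 3(a). ∎

For the disk and $k=3$, the hypothesis follows from $j_{3/2,1}<j_{2,1}<j_{0,2}$. So Proposition 12 also gives a short proof of Sundqvist's equality $\mathfrak L_3(B^2)=j_{3/2,1}^2$.
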